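\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Fekete Points and the Equilibrium Measure]{On the Wasserstein Distance between Fekete Points and the Equilibrium Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fekete points, Thomson problem, Korevaar's conjecture, Wasserstein distance, Discrepancy, Newtonian energy.}
\subjclass[2020]{31B15, 11K38, 49Q22, 52C35.}

\begin{abstract} We study $N$ equal charges of least Newtonian energy on a smooth closed hypersurface $\Sigma \subset \R^{d+1}$, $d \geq 2$; for $\Sigma = \mathbb{S}^2$ this is Thomson's problem. Korevaar conjectured in 1996 that their discrepancy with respect to the equilibrium measure $\omega$ is $O(N^{-1/d})$, and G\"otz proved this up to a factor $\log N$. We prove the conjecture in the stronger form
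$$ W_\infty\left( \frac1N \sum_{i=1}^N \delta_{x_i}, \omega \right) \leq \frac{c_\Sigma}{N^{1/d}}.$$
We follow the scheme of Brown and Steinerberger: smooth the measure, then transport it along a solution of a linear equation. In the supremum norm this scheme pays once for every dyadic scale. The payments turn out to be summable because the stress in a minimizing configuration is, on average, a pure pressure. We also obtain the second term of the minimal energy with a power saving in the error.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}
Place $N$ electrons on a conductor and let them settle into a position of least energy. The resulting configurations are called Fekete points. Even on the round sphere they are known only for a handful of values of $N$. As $N \rightarrow \infty$ they approximate the continuous equilibrium distribution of the conductor, and one would like to know how well.

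On a $d$-dimensional surface the typical distance between neighbors is $N^{-1/d}$. The best one can hope for is that every electron can be spread over a region of that size so that the pieces add up exactly to the equilibrium distribution. A region would then contain the right number of electrons up to an error proportional to its perimeter. This leads to three questions.
\begin{enumerate}
\item Is the counting error for Fekete points bounded by the perimeter?
\item Can all the charge be put in place by moving none of it further than $O(N^{-1/d})$?
\item Which property of minimizers is responsible?
\end{enumerate}
A positive answer to the first question was conjectured by Korevaar \cite{kor}; see \cite{bg, mm} for accounts of the problem on the sphere. We answer the second question, which implies the first.

\subsection{Setup.}
Let $d \geq 2$ and let $\Sigma \subset \R^{d+1}$ be a compact connected $C^\infty$ hypersurface without boundary. We write
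$$ g(z) = |z|^{1-d} \qquad \mbox{and} \qquad U^\tau = g * \tau$$
for the Newtonian kernel and the potential of a measure $\tau$. The equilibrium measure $\omega$ is the probability measure on $\Sigma$ whose potential is equal to a constant $V$ on $\Sigma$. Its density $\rho$ with respect to surface measure is smooth and, by Hopf's lemma, positive. Throughout, $x_1, \dots, x_N \in \Sigma$ is any configuration attaining
$$ \mathcal{E}_N = \min \sum_{i \neq j} g(x_i - x_j), \qquad \mbox{and} \qquad \mu_N = \frac1N \sum_{i=1}^N \delta_{x_i}.$$
The distance $W_\infty(\mu_N, \omega)$ is the least $t$ for which some coupling of the two measures is concentrated on pairs at geodesic distance at most $t$. It dominates all the Wasserstein distances $W_p$. Since $N$ balls of radius $cN^{-1/d}$ cannot cover $\Sigma$ when $c$ is small, it is at least $cN^{-1/d}$.

Following Sj\"ogren \cite{sjo}, we call a Borel set $A \subset \Sigma$ \emph{$K$-regular} if
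$$ \omega\left( \left\{ x \in \Sigma: \dist(x, \partial A) \leq t \right\} \right) \leq K t \qquad \mbox{for all}~t > 0.$$
Spherical caps are $K$-regular with $K$ depending only on $d$. An \emph{$a$-bump} is a smooth function or vector field on Euclidean space, supported in a ball of radius $O(a)$, whose derivatives of order $k$ are $O_k(a^{-k})$ for every $k \geq 0$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Sigma$ and on the constants implicit in the hypotheses, but never on $N$ or on a length scale.

\subsection{Existing Results for Fekete Points.}
Dahlberg \cite{dahl} proved that the points are $cN^{-1/d}$-separated. Early discrepancy bounds, with exponents smaller than $1/d$, are due to Kleiner \cite{kleiner} and Sj\"ogren \cite{sjo2}. The best estimate known to us is the following.

\begin{theorem}[G\"otz \cite{gotz}] For every $K$-regular set $A$,
$$ |\mu_N(A) - \omega(A)| \lesssim_K \frac{\log N}{N^{1/d}}.$$
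\end{theorem}

Korevaar's conjecture is that the logarithm can be removed. Marzo \& Mas \cite{mm} bound the cap discrepancy for a whole range of Riesz kernels on the sphere, but for the Newtonian kernel their exponent is weaker than that of Theorem 1. Away from the surface there is no logarithm.

\begin{theorem}[Korevaar \& Monterie \cite{km}] At distance at least $\varepsilon$ from $\Sigma$,
$$ |U^{\mu_N} - U^\omega| + |\nabla U^{\mu_N} - \nabla U^\omega| \lesssim_\varepsilon N^{-1/d}.$$
\end{theorem}

There is a parallel theory for charges confined by an external field in flat space. Counting errors of the order of the perimeter are known in cubes when the charges fill a region of full dimension and interact by the Coulomb kernel \cite{as, rs}; for Riesz kernels see \cite{peilen, pr}. Charges on a surface are more delicate. The field lives in one dimension more than the charges, and every dyadic scale can contribute an error of the size of the perimeter.

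\subsection{Existing Results on Transport.}
Brown \& Steinerberger \cite{bs} obtain optimal transport rates for Kronecker sequences from the inequality
$$ W_2(\mu, dx) \lesssim \sqrt{t} + \| e^{t\Delta} \mu \|_{\dot H^{-1}},$$
which combines a smoothing step from \cite{stein0} with an estimate of Peyre \cite{peyre}. One first spreads each point over a short distance. One then writes the remaining error as a divergence and lets the mass follow the corresponding vector field. The same idea gives the optimal $W_2$ rate for minimizers of the Green energy when $d \geq 3$ \cite{stein3}; see \cite{borda} for recent applications to arithmetic point sets.

We use this scheme in the supremum norm, with a compactly supported smoothing in place of the heat kernel. (The relation between $W_\infty$ and bounded vector fields is studied by Sodin \& Tsirelson \cite{st}.) Let $D(t)$ be the largest value of $|\int \varphi \, d(\mu_N - \omega)|$ over a suitable fixed class of $t$-bumps. If $D(t_0)/t_0^d$ is small, the argument of \S 3.8 gives
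$$ \boxed{ W_\infty(\mu_N, \omega) \lesssim t_0 + \sum_{t = 2^j t_0 \leq 1} t^{1-d} D(t). }$$
Classical potential theory bounds each term of the sum by $O(N^{-1/d})$, see \eqref{bump} below. There are about $\log N$ terms, which explains Theorem 1. Our task is to show that the intermediate scales contribute much less.

\section{Main Results}
\subsection{Transport.} Our main result answers the second question.

\begin{theorem} Fekete points on $\Sigma$ satisfy
$$ W_\infty(\mu_N, \omega) \lesssim N^{-1/d}.$$
\end{theorem}

No set of $N$ points has a better rate. The result holds for every minimizer, in every dimension $d \geq 2$, and requires no information about crystallization. We have not tried to minimize the smoothness of $\Sigma$.

\subsection{Discrepancy.} Korevaar's conjecture is a consequence.

\begin{theorem} For every $K$-regular set $A \subset \Sigma$,
$$ |\mu_N(A) - \omega(A)| \lesssim K N^{-1/d}.$$
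In particular, Fekete points on $\mathbb{S}^d$ have spherical cap discrepancy $O(N^{-1/d})$.
\end{theorem}

Solutions of Thomson's problem therefore put the correct number of electrons into every cap, up to $O(\sqrt N)$. The first estimate cannot be improved. Indeed, the Fekete points within distance $CN^{-1/d}$ of a fixed smooth closed submanifold of codimension one in $\Sigma$ form an $O(1)$-regular set $A$ with $\omega(A) = 0$, and $\mu_N(A) \sim N^{-1/d}$ by Theorem 3. We do not know whether the rate is sharp for caps.

\subsection{Smooth test functions.} The gain at intermediate scales takes this form.

\begin{theorem} Let $N^{-1/d} \leq t \leq 1$, let $\varphi$ be a $t$-bump and put $R = tN^{1/d}$. Then
$$ \left| \sum_{i=1}^N \varphi(x_i) - N \int \varphi \, d\omega \right| \lesssim R^{d-1} \left( R^{-1/40} + t \log \frac2t \right).$$
If $\Sigma$ is a sphere, the term $t \log(2/t)$ can be omitted.
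\end{theorem}

On the sphere, the case $t=1$ improves the bound in Theorem 2 to $N^{-41/(40d)}$. The exponent $1/40$ has not been optimized. The proof has three steps, which also answer the third question.
\begin{enumerate}
\item A piece of a minimizer can be replaced by any sheared piece of a minimizer, taken from anywhere, with errors of lower order than its volume.
\item Hence all pieces have the same normalized energy, and shearing does not change it to first order. The averaged stress is a multiple of the identity, determined by the local density.
\item The forces are in balance, so the gradient of the averaged potential is given by the divergence of the averaged stress. It is therefore small.
\end{enumerate}
Equidistribution of energy by cutting and pasting goes back to Alberti, Choksi \& Otto \cite{aco} and, for point charges, to Rota Nodari \& Serfaty \cite{rs}. Controlling the anisotropy of the stress by comparing energies is an idea from the fluctuation theory of Coulomb gases, due to Lebl\'e \& Serfaty \cite{ls} and Serfaty \cite{serfaty}. Our implementation uses the maximum principle and needs no screening construction.

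\subsection{The energy.} Step (1) also allows us to compare different values of $N$.

\begin{theorem} There is a constant $\gamma_d$, depending only on $d$, such that
$$ \mathcal{E}_N = V N^2 + \gamma_d N^{2 - \frac1d} \int_\Sigma \rho^{\frac{d-1}{d}} \, d\omega + O\left( N^{2 - \frac1d - \frac{1}{20d}} \right).$$
\end{theorem}

For the order of the second term on the sphere, and its conjectured value on $\mathbb{S}^2$, see Kuijlaars \& Saff \cite{ks}; we do not determine $\gamma_d$. Expansions of this type are known for Riesz energies with an external field in flat space \cite{ps} and for the logarithmic energy on $\mathbb{S}^2$ \cite{betermin}. It would be interesting to know for which kernels $|z|^{-s}$ with $s > d-1$ the analogue of Theorem 3 holds.

\section{Proofs}

\subsection{Notation and recurring computations.}
We may assume that $N$ is large. We magnify everything by $L = N^{1/d}$ and put
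$$ M = L\Sigma, \qquad X = \{Lx_1, \dots, Lx_N\}, \qquad \mu = \sum_{x \in X} \delta_x, \qquad m = \theta \sigma,$$
where $\sigma$ is surface measure on $M$ and $\theta(x) = \rho(x/L)$. Then $m(M) = N$, $\theta \sim 1$, $|\nabla^k \theta| \lesssim L^{-k}$ and $U^m = LV$ on $M$. We set
$$ \nu = \mu - m, \qquad u = U^\nu, \qquad \beta = \frac{d-1}{d}.$$
Fix a smooth radial function $0 \leq \chi \leq 1$ with $\chi(z) = 1$ for $|z| \leq 1$ and $\chi(z) = 0$ for $|z| \geq 2$, and let $g_a(z) = \chi(z/a) g(z)$. We use the same symbols for the same radial functions on $\R^d$. A bump on $M$ is the restriction of a bump; functions on $M$ with the corresponding support and derivative bounds extend to bumps along the normals. A set is \emph{separated} if its mutual distances are $\gtrsim 1$. Double integrals always omit the diagonal.

Let $\tau$ be the counting measure of a separated set plus a measure of bounded density, on $M$ or on $\R^d$. Summing over dyadic annuli shows that, for $\ell \geq 1$,
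\begin{equation} \label{crude}
\iint_{x \in E,~ |x-y| \lesssim \ell} |x-y|^{1-d} \, d|\tau|(x) \, d|\tau|(y) \lesssim n \ell
\end{equation}
whenever $E$ can be covered by $n$ unit balls. At longer range we need cancellation.

\begin{lemma} \label{cancel} Let $1 \lesssim a \lesssim t$. Let $\tau, \tau'$ be signed measures on $\R^d$ that give mass $O(a^{d-3/4})$ to every box of diameter $O(a)$, and let $\tau$ be supported in a ball of radius $t$.
\begin{enumerate}
\item[(i)] If $|\nabla^k f| \lesssim a^{-k}$ for all $k \geq 0$, then $|\int f d\tau| \lesssim t^d a^{-3/4}$.
\item[(ii)] If $K(x,y)$ is supported in $|x-y| \lesssim a$ and $|\nabla^k K| \lesssim a^{1-d-k}$ for all $k \geq 0$, then $|\iint K d\tau d\tau'| \lesssim t^d a^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof} For an $a$-bump $f$, write $f(x)$ as the integral of $\partial_1 \cdots \partial_d f$ over the orthant below $x$. Fubini's theorem then gives $|\int f d\tau| \lesssim a^{d-3/4}$, and (i) follows from a partition of unity with $O((t/a)^d)$ elements. The same bound for bumps shows that $\int K(x,y) d\tau'(y)$ is $a^{1/4}$ times a function as in (i).
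\end{proof}

\begin{lemma} \label{div} Let $1 \leq a \leq L$ and let $h$ be an $a$-bump on $M$ with $\int h \, d\sigma = 0$. Then $h = a \diver \xi$, where $\xi$ is a tangent vector field and an $a$-bump.
\end{lemma}
\begin{proof} If $a \leq cL$ with $c$ small, we work in a coordinate patch centered at the bump and write $h \, d\sigma = h_0 \, dz$. Let $\eta$ be a one-dimensional $a$-bump centered at the origin, normalized to have integral one, and put
$$ h_i = \eta(z_1) \cdots \eta(z_i) \int h_0 \, dz_1 \cdots dz_i, \qquad v_i = \int_{-\infty}^{z_i} (h_{i-1} - h_i) \, dz_i.$$
Then $v_i/a$ is an $a$-bump and $\sum_i \partial_i v_i = h_0$, because $h_d = 0$. Dividing $v/a$ by the area element gives $\xi$. If $a > cL$, we rescale to the connected surface $\Sigma$, solve Poisson's equation there and use elliptic regularity.
\end{proof}

\subsection{The potential is bounded.}
The estimates of this subsection are of a classical kind, compare \cite{dahl, gotz, km}. For a finite set $X' \subset M$ with counting measure $\mu'$, let $E(X') = \sum_{x \neq y \in X'} g(x-y)$ and
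$$ F(X') = \iint g(x-y) \, d(\mu' - m) \, d(\mu' - m) = E(X') - 2LV \cdot \# X' + LVN.$$

\begin{lemma} \label{apriori} The set $X$ is separated, and
$$|u(x)| \lesssim 1 + \dist(x,X)^{1-d} \qquad \mbox{on}~\R^{d+1}.$$
Moreover, every finite set $X' \subset M$ satisfies $F(X') \geq F(X) - C \,|\# X' - N|$.
\end{lemma}
\begin{proof} Replace each point $y \in X$ by the uniform probability measure on the unit sphere around it, whose potential is $\min(g(\cdot - y), 1)$. This creates a self-energy of $1$ per point and does not increase the interactions between points. It changes the interaction of each point with $m$ by $O(1)$. Since the Newtonian energy of a signed measure is nonnegative, $F(X) \geq -CN$.

For $y \in X$ let $u_y = u - g(\cdot - y)$. Moving $y$ cannot lower the energy and $U^m$ is constant on $M$, so $u_y(y) = \min_M u_y$. As $\int u_y \, dm = -LV < 0$, we get $u_y(y) \leq 0$ for all $y \in X$. On the other hand $\sum_y u_y(y) = F(X) \geq -CN$. Hence $u \geq u_y \geq -C$ on $M$ for some $y$, and $u \geq -C$ on $\R^{d+1}$ by the minimum principle.

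Let $y \neq y'$ be points of $X$ with $|y-y'| \leq 1$, and let $B = B(y,2)$. The function $u_y - g(\cdot - y') + U^{m|_B}$ is superharmonic in $B$ and at least $-C$ on $\partial B$. Evaluating it at $y$ and using $U^{m|_B} \lesssim 1$ gives $g(y-y') \leq u_y(y) + C \leq C$. Thus the mutual distances in $X$ are at least some constant $4c$.

Now let $B = B(y,2c)$. The function $u_y + U^{m|_B}$ is harmonic in $B$, bounded below by $-C$, and at most $C$ at the center. By Harnack's inequality, $|u_y| \lesssim 1$ in $B(y,c)$. Outside the union of these smaller balls $u$ is subharmonic and tends to zero at infinity, so it is bounded above there too.

It remains to compare with $X'$; let $n = \# X'$. If $n < N$, then $U^{\mu' - m}$ has negative mean with respect to $m$, and adding a point where it is negative lowers $F$. Repeating this shows that $F(X') \geq F(X)$. If $n \geq N$, averaging over the $N$-point subsets of $X'$ gives
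$$ E(X') \geq \frac{n(n-1)}{N(N-1)} E(X) \geq E(X) + \frac{2(n-N)}{N} E(X).$$
Since $E(X) = F(X) + LVN \geq (LV - C)N$, the claim follows.
\end{proof}

In particular, the average of $|u|$ over any ball of radius $a \gtrsim 1$ in $\R^{d+1}$ is $O(1)$. Because $\nu$ is a constant multiple of $\Delta u$, integration by parts gives
\begin{equation} \label{bump}
\left| \int \varphi \, d\nu \right| \lesssim a^{d-1} \qquad \mbox{for every $a$-bump}~\varphi.
\end{equation}
Also, $a^{d+1}\Delta (g - g_a)$ is an $a$-bump, and the long-range potential $f_a = (g - g_a) * \nu$ is a constant multiple of $u * \Delta(g-g_a)$. Therefore
\begin{equation} \label{far}
|\nabla^k f_a| \lesssim a^{-k} \qquad \mbox{for all}~k \geq 0.
\end{equation}

\subsection{Flat pictures.}
Let $\ell_0$ be a large constant. We work with three scales,
$$ \ell_0 \leq \ell \leq L^{1/10}, \qquad r = \ell^3, \qquad b = \ell^5.$$
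The first is the range of the interaction, the second is the size of the pieces that we exchange, and the third is the scale on which we average. Note that $b^2 \leq L$.

For $p \in M$ let $\pi_p$ be the orthogonal projection onto $T_pM \cong \R^d$ and put
$$ \kappa_p(x) = \theta(p)^{1/d} \pi_p(x-p).$$
This maps a neighborhood $M_p \subset M$ of $p$ diffeomorphically onto $B(0,10b) \subset \R^d$. On $M_p$ we have
\begin{equation} \label{chart}
|\kappa_p x - \kappa_p y| = \theta(p)^{1/d} |x-y| \left(1 + O(b/L)\right), \qquad (\kappa_p)_* m = \left(1 + O(b/L)\right) dz.
\end{equation}
Let $Y_p = \kappa_p(X \cap M_p)$. For a discrete set $Y \subset \R^d$, let $\nu_Y$ be its counting measure minus Lebesgue measure. We say that $Y$ is \emph{regular} in a ball if it is separated and
$$ |\nu_Y(\Omega)| \lesssim D^{d-3/4}$$
for every $D \geq 1$ and every convex subset $\Omega$ of the ball of diameter at most $D$. This property is preserved by translations and by linear maps of determinant one and bounded norm.

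\begin{lemma} \label{regular} Each $Y_p$ is regular in $B(0,5b)$.
\end{lemma}
\begin{proof} Let $\varphi$ be an $a$-bump supported in $B(0,10b)$, with $1 \leq a \lesssim b$. The height of $M_p$ over the tangent plane is $O(b^2/L) = O(1)$, so $\varphi \circ \kappa_p$ is an $a$-bump on $M$. By \eqref{bump} and \eqref{chart},
$$ \left| \int \varphi \, d\nu_{Y_p} \right| \lesssim a^{d-1} + a^d b/L \lesssim a^{d-1}.$$
We may assume that $4 \leq D \leq 10b$. Let $\phi_a$ be a standard mollifier of radius $a$, and telescope $1_\Omega$ along the functions $1_\Omega * \phi_a$ with dyadic $1 \leq a \leq D/4$. The first term $1_\Omega - 1_\Omega * \phi_1$ is supported within distance $1$ of $\partial \Omega$ and contributes $O(D^{d-1})$ by separation. Each difference $1_\Omega * (\phi_a - \phi_{2a})$ is supported within distance $2a$ of $\partial\Omega$ and is a sum of $O((D/a)^{d-1})$ $a$-bumps. The last term is a $D$-bump. Altogether $|\nu_{Y_p}(\Omega)| \lesssim D^{d-1} \log D$.
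\end{proof}

Call a kernel $K$ on $\R^d \setminus \{0\}$ \emph{admissible} if it is supported in $|z| \lesssim \ell$ and satisfies $|\nabla^k K(z)| \lesssim |z|^{1-d-k}$ for all $k \geq 0$. For a separated set $Y$ we define the signed measure
$$ \lambda[Y,K](\Omega) = \iint_{x \in \Omega} K(x-y) \, d\nu_Y(x) \, d\nu_Y(y).$$
By \eqref{crude}, its total variation on a unit ball is $O(\ell)$. Fix a smooth radial probability density $w$ supported in the unit ball of $\R^d$, let $w_b = b^{-d} w(\cdot/b)$, and put
$$ \langle K \rangle_p = \int w_b \, d\lambda[Y_p, K].$$
Split $K$ into dyadic pieces. The part with $|z| \lesssim 1$ contributes $O(1)$ by \eqref{crude}. The piece at scale $a$ contributes $O(a^{-1/2})$ by Lemmas \ref{cancel} and \ref{regular}. Thus, for admissible $K$,
\begin{equation} \label{avg}
|\langle K \rangle_p| \lesssim 1, \qquad \mbox{and} \qquad |\langle K \rangle_p| \lesssim \ell^{-1/2} \quad \mbox{if $K$ is supported in $|z| \sim \ell$}.
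\end{equation}

\subsection{Cutting and pasting.}
The next lemma says that no regular set has noticeably less energy in a ball than the minimizer has.

\begin{lemma} \label{paste} Let $q \in M$, let $B \subset \R^d$ be a ball of radius $r$ centered in $B(0,2b)$, and let $Z$ be regular in the concentric ball of radius $2r$. Then
$$ \lambda[Y_q, g_\ell](B) \leq \lambda[Z, g_\ell](B) + C r^d \ell^{-1/2}.$$
\end{lemma}
\begin{proof} Let $B^-$ be the concentric ball of radius $r-1$. The set $Y' = (Y_q \setminus B) \cup (Z \cap B^-)$ is separated. Let $X'$ be obtained from $X$ by replacing $X \cap M_q$ with $\kappa_q^{-1}(Y')$. Let $\tau$ be the counting measure of $X'$ minus that of $X$, and put $\nu' = \nu + \tau$.

In the chart, $\tau$ is supported in $B$. It gives mass $O(D^{d-3/4})$ to every box of diameter at most $D$, for $D \geq 1$: both $Y_q$ and $Z$ are regular, and the box meets $B \setminus B^-$ in volume $O(D^{d-1})$. In particular $|\# X' - N| \lesssim r^{d-3/4}$, and Lemma \ref{apriori} gives
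\begin{equation} \label{minimal}
F(X') - F(X) \geq - C r^{d-3/4}.
\end{equation}
We evaluate the left side by writing $g = g_a + (g - g_a)$ with $a = \theta(q)^{-1/d} \ell$.

The long-range part is
$$ 2 \int f_a \, d\tau + \iint (g - g_a)(x-y) \, d\tau \, d\tau.$$
We read both integrals in the chart, which preserves the derivative bounds. The first is $O(r^d \ell^{-3/4})$ by \eqref{far} and Lemma \ref{cancel}(i). In the second we write $g - g_a$ as the sum of the kernels $g_{2a'} - g_{a'}$ over $a' = 2^j a$, $j \geq 0$. Only those with $a' \lesssim r$ contribute, and Lemma \ref{cancel}(ii) bounds the total by $O(r^d \ell^{-1/2})$.

The short-range part is $\iint g_a(x-y) (d\nu' d\nu' - d\nu \, d\nu)$. If $x \notin \kappa_q^{-1}(B)$, there is a contribution only when $x$ is within $O(\ell)$ of the boundary of this set. By \eqref{crude} these pairs contribute $O(\ell^2 r^{d-1})$. For the other pairs we pass to the chart by \eqref{chart}, which by \eqref{crude} costs $O(r^d \ell b/L)$, and obtain
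$$ \theta(q)^\beta \left( \lambda[Y', g_\ell](B) - \lambda[Y_q, g_\ell](B) \right).$$
Finally, $Y'$ and $Z$ agree in $B^-$, so replacing $Y'$ by $Z$ costs another $O(\ell^2 r^{d-1})$. All of these errors are $O(r^d/\ell)$. Comparison with \eqref{minimal} finishes the proof.
\end{proof}

\subsection{The stress is a pressure.}

\begin{lemma} \label{stress} There is a number $\gamma = \gamma(X, \ell) = O(1)$ such that, for all $p \in M$ and all $d \times d$ matrices $T$,
$$ \langle g_\ell \rangle_p = \gamma + O(\ell^{-1/2}), \qquad \langle Tz \cdot \nabla g_\ell(z) \rangle_p = -\beta \gamma \tr T + O\left( \|T\| \ell^{-1/4} \right).$$
\end{lemma}
\begin{proof} Fix $q \in M$, let $B = B(0,r)$ and define $\gamma = \lambda[Y_q, g_\ell](B)/|B|$. Let $|y| \leq b$ and let $A$ be a matrix with $\det A = 1$ and $\|A\|, \|A^{-1}\| \leq 3$. Lemma \ref{paste} with $Z = A(Y_p - y)$ and a change of variables give
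$$ \frac{1}{|B|} \lambda[Y_p, g_\ell \circ A](y + A^{-1}B) \geq \gamma - C\ell^{-1/2}.$$
Applying Lemma \ref{paste} at the point $p$, with the ball $y + B$ and $Z = Y_q + y$, gives in the other direction
$$ \frac{1}{|B|} \lambda[Y_p, g_\ell](y + B) \leq \gamma + C\ell^{-1/2}.$$
We integrate both inequalities against $w_b(y) dy$. The convolution of $w_b$ with the normalized indicator function of $A^{-1}B$ is supported in $B(0,2b)$ and differs from $w_b$ by $O(r b^{-d-1})$. Replacing it by $w_b$ therefore costs $O(\ell r/b) = O(1/\ell)$, and
\begin{equation} \label{shear}
\langle g_\ell \circ A \rangle_p \geq \gamma - C\ell^{-1/2}, \qquad \langle g_\ell \rangle_p = \gamma + O(\ell^{-1/2}).
\end{equation}
In particular $\gamma = O(1)$ by \eqref{avg}.

Suppose that $\tr T = 0$ and $\|T\| \leq 1$, and let $f(t) = \langle g_\ell \circ e^{tT} \rangle_p$ for $|t| \leq 1$. The kernels $\partial_t^2 (g_\ell \circ e^{tT})$ are uniformly admissible, so $|f''| \lesssim 1$ by \eqref{avg}. By \eqref{shear}, $f(\pm t) \geq f(0) - C\ell^{-1/2}$. Taking $t = \ell^{-1/4}$ yields
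$$ |\langle Tz \cdot \nabla g_\ell(z) \rangle_p| = |f'(0)| \lesssim \ell^{-1/4}.$$
When $T$ is the identity we use homogeneity. The admissible kernel $z \cdot \nabla g_\ell + (d-1) g_\ell$ is supported in $|z| \sim \ell$, so $\langle z \cdot \nabla g_\ell \rangle_p = -(d-1)\gamma + O(\ell^{-1/2})$. The general case follows by linearity.
\end{proof}

\subsection{The balance of forces.}
Lemma \ref{apriori} says that averages of $u$ are bounded. We now show that they are nearly constant.

\begin{lemma} \label{force} Let $1 \leq R \leq L$ and let $h$ be an $R$-bump on $M$ with $\int h \, d\sigma = 0$. Then
$$ \left| \int u h \, d\sigma \right| \lesssim R^d \left( R^{-1/40} + \frac{R}{L} \right).$$
If $\theta$ is constant, the term $R/L$ can be omitted.
\end{lemma}
\begin{proof} For bounded $R$ this follows from Lemma \ref{apriori}, so we may take $\ell = R^{1/10} \geq \ell_0$. By Lemma \ref{div}, $h = R \diver(\theta \xi)$, where $\xi$ is a tangent field and an $R$-bump. Put
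$$ k(x,y) = (\xi(x) - \xi(y)) \cdot \nabla g(x-y).$$
This kernel is symmetric and $O(R^{-1}|x-y|^{1-d})$.

\textit{An identity.} The tangential force on each point of $X$ vanishes, so $\iint k \, d\mu \, d\mu = 0$. Let $\Phi_t$ be the flow of $\xi$ on $M$. For $y \in M$ we differentiate
$$ \int g(\Phi_t x - \Phi_t y) \, dm(x) = U^{(\Phi_t)_* m}(\Phi_t y)$$
at $t=0$. On the left we use dominated convergence. On the right we use that the single layer potential of a smooth density is smooth along $M$, and that $U^m$ is constant there. The result is
$$ \int k(x,y) \, dm(x) = - \int g(x-y) \diver(\theta \xi)(x) \, d\sigma(x).$$
The integral of the right side against $dm(y)$ vanishes, again because $U^m$ is constant. Expanding $\mu = \nu + m$ in $\iint k \, d\mu \, d\mu = 0$, we obtain
\begin{equation} \label{balance}
\frac{2}{R} \int u h \, d\sigma = \iint k \, d\nu \, d\nu.
\end{equation}

\textit{Long range.} Let $R'$ be the first of the numbers $2^j \ell$ that is at least $R$, and write
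$$ g = g_\ell + \sum_{\ell \leq a = 2^j \ell < R'} (g_{2a} - g_a) + (g - g_{R'}).$$
This splits $k$ accordingly. The last piece contributes $2\int \xi \cdot \nabla f_{R'} \, d\nu = O(R^{d-2})$ by \eqref{bump} and \eqref{far}. On $M \times M$, the piece at scale $a$ is $R^{-1} a^{1-d}$ times a sum of $O((R/a)^d)$ $a$-bumps in the pair $(x,y)$. Applying \eqref{bump} in each variable bounds its contribution by
$$ R^{-1} a^{1-d} (R/a)^d a^{2d-2} = R^{d-1}/a.$$
Altogether the long range contributes $O(R^{d-1}/\ell)$.

\textit{Short range.} Let $k_\ell(x,y) = (\xi(x) - \xi(y)) \cdot \nabla g_\ell(x-y)$. Put $W_p(x) = w_b(\kappa_p x)$ for $x \in M_p$, and $W_p(x) = 0$ otherwise. By \eqref{chart} we have $|\kappa_p x| = |\kappa_x p| (1 + O(b/L))$ when $|x-p| \lesssim b$ and both are defined. Since $w$ is radial, it follows that
$$ \int W_p(x) \, dm(p) = 1 + O(b/L) \qquad \mbox{for all}~x \in M.$$
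Hence, by \eqref{crude},
\begin{equation} \label{local}
\iint k_\ell \, d\nu \, d\nu = \int \left( \iint W_p(x) k_\ell(x,y) \, d\nu \, d\nu \right) dm(p) + O\left( R^{d-1} \ell b/L \right).
\end{equation}
Only points $p$ in a set of measure $O(R^d)$ contribute.

Let $T_p$ be the restriction of $\pi_p D\xi(p)$ to $T_pM$. Then $\|T_p\| \lesssim 1/R$ and $\tr T_p = \diver \xi(p)$. For $x,y \in M_p$ we have
$$ \xi(x) - \xi(y) = D\xi(p)(x-y) + O(bR^{-2}|x-y|),$$
and $x-y = \pi_p(x-y) + O(|x-y| b/L)$. With $z = \kappa_p x - \kappa_p y$ and $\ell' = \theta(p)^{1/d}\ell$, this gives
$$ k_\ell(x,y) = \theta(p)^\beta \, T_p z \cdot \nabla g_{\ell'}(z) + O\left( b R^{-2} |x-y|^{1-d} \right),$$
where both sides vanish unless $|x-y| \lesssim \ell$. By \eqref{crude} and \eqref{chart}, the inner integral in \eqref{local} is therefore
$$ \theta(p)^\beta \langle T_p z \cdot \nabla g_{\ell'}(z) \rangle_p + O(\ell b R^{-2}).$$
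By \eqref{avg}, replacing $\ell'$ with $\ell$ costs $O(R^{-1}\ell^{-1/2})$. We now apply Lemma \ref{stress}, integrate in $p$, and use $\ell b/R = \ell^{-4}$. Together with the long-range bound and \eqref{balance}, this yields
$$ \frac2R \int u h \, d\sigma = -\beta\gamma \int \theta^{1+\beta} \diver \xi \, d\sigma + O\left( R^{d-1} \ell^{-1/4} \right).$$
After an integration by parts, the integral on the right is $O(R^d/L)$. It is zero if $\theta$ is constant.
\end{proof}

\subsection{Smooth Test Functions: Proof of Theorem 5}
\begin{proof} We use two standard facts. First, the single layer operator, which sends a density on $\Sigma$ to its potential on $\Sigma$, is a bijection of $C^\infty(\Sigma)$, and its inverse $P$ is a pseudodifferential operator of order one \cite[Ch.~7, \S 11]{taylor}. Second, away from the diagonal, the derivatives of order $k$ of the kernel of such an operator are $O(|x-y|^{-d-1-k})$ \cite[Ch.~7, \S 2]{taylor}. For a $t$-bump $\varphi$ we also have $|\nabla^k P\varphi| \lesssim t^{-1-k}$, by inserting the Fourier transform of $\varphi$ in local coordinates.

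After magnification, $\varphi$ is an $R$-bump, which we may assume to be centered at some $p \in M$. The preceding facts show that $\varphi = U^{\psi \sigma}$ on $M$, where
$$ |\nabla^k \psi(x)| \lesssim R^d \left( R + |x-p| \right)^{-d-1-k}.$$
By the symmetry of $g$,
$$ \int \varphi \, d\nu = \int u \psi \, d\sigma, \qquad \int \psi \, d\sigma = \frac{1}{LV} \int \varphi \, dm = O(R^d/L), \qquad \int u \, dm = 0.$$

Let $a_j = 2^j R$ for $0 \leq j \leq J$, where $L/2 < a_J \leq L$. Put $\chi_j = \chi((\cdot - p)/a_j)$ for $0 \leq j < J$, and $\chi_J = 1$. Define
$$ c_j = \int \chi_j \psi \, d\sigma, \qquad \eta_j = \frac{\theta \chi_j}{\int \chi_j \, dm}, \qquad h_j = (\chi_j - \chi_{j-1}) \psi - c_j \eta_j + c_{j-1} \eta_{j-1},$$
where terms with index $-1$ are zero. The bounds on $\psi$ and on its integral give $|c_j| \lesssim R^d/a_j$. Thus $h_j$ is $R^d a_j^{-d-1}$ times an $a_j$-bump, and $\int h_j \, d\sigma = 0$. Moreover $\psi = \sum_j h_j + c_J \theta/N$, and the last term integrates to zero against $u \, d\sigma$. Lemma \ref{force} gives
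$$ \left| \int \varphi \, d\nu \right| \lesssim \sum_{j=0}^J \frac{R^d}{a_j} \left( a_j^{-1/40} + \frac{a_j}{L} \right) \lesssim R^{d-1} \left( R^{-1/40} + \frac RL \log \frac{2L}{R} \right).$$
On a sphere $\theta$ is constant and the terms $a_j/L$ are absent.
\end{proof}

\subsection{Transport: Proofs of Theorems 3 and 4}
\begin{proof}[Proof of Theorem 3] Let $a_0$ be a large constant and consider the scales $a = 2^j a_0 \leq L$. For each of them choose a partition of unity $(\varphi_i^a)_i$ on $M$ by nonnegative $a$-bumps, with boundedly overlapping supporting balls and with $\int \varphi_i^a \, dm \sim a^d$. At the largest scale we take the single function $1$. Define
$$ p_i^a = \frac{\theta \varphi_i^a}{\int \varphi_i^a \, dm}, \qquad \theta_a = \sum_i \left( \int \varphi_i^a \, d\mu \right) p_i^a.$$
Each $p_i^a$ is a probability density, and $\theta_a = \theta$ at the largest scale.

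We first smooth. The measure
$$ \sum_i \varphi_i^{a_0}(x) \, p_i^{a_0}(y) \, d\mu(x) \, d\sigma(y)$$
couples $\mu$ with $\theta_{a_0} \sigma$ and moves mass by $O(a_0)$. By \eqref{bump} we have $\theta_{a_0} = \theta (1 + O(1/a_0))$. We fix $a_0$ so that $\theta_{a_0} \geq \theta/2$.

Next we write the remaining error as a divergence. Since $\theta_a - \theta = \sum_i (\int \varphi_i^a d\nu) p_i^a$, we have
$$ \theta_a - \theta_{2a} = \sum_{i,j} \left( \int \varphi_i^a \varphi_j^{2a} \, d\nu \right) \left( p_i^a - p_j^{2a} \right).$$
If the supports of $\varphi_i^a$ and $\varphi_j^{2a}$ meet, then $a^d(p_i^a - p_j^{2a})$ is an $a$-bump of integral zero. By Lemma \ref{div}, $p_i^a - p_j^{2a}$ is the divergence of a smooth field of size $O(a^{1-d})$, supported in a ball of radius $O(a)$. These balls have bounded overlap. The coefficients are controlled by Theorem 5, and so $\theta_a - \theta_{2a} = \diver v_a$ with
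$$ \|v_a\|_{L^\infty} \lesssim a^{-1/40} + \frac aL \log \frac{2L}{a}.$$
The sum of these bounds over all scales is $O(1)$. Hence $\theta_{a_0} - \theta = \diver v$ for a smooth tangent field $v$ with $\|v\|_{L^\infty} \lesssim 1$.

Finally we let the mass flow, as in \cite{moser, peyre}. For $0 \leq t \leq 1$, the densities $\theta^t = (1-t)\theta_{a_0} + t\theta$ are at least $\theta/2$ and satisfy $\partial_t \theta^t + \diver v = 0$. The flow of $v/\theta^t$ therefore carries $\theta_{a_0}\sigma$ to $m$ in unit time, at speed $O(1)$. Composing the two steps gives a coupling of $\mu$ and $m$ that moves mass by $O(1)$. It remains to shrink by the factor $L$.
\end{proof}

\begin{proof}[Proof of Theorem 4] Let $t = W_\infty(\mu_N, \omega)$ and take an optimal coupling. If exactly one point of a coupled pair lies in $A$, then a shortest path between them meets $\partial A$, so both points are within distance $t$ of $\partial A$. Thus
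$$ |\mu_N(A) - \omega(A)| \leq \omega\left( \left\{ x : \dist(x, \partial A) \leq t \right\} \right) \leq Kt,$$
and Theorem 3 applies.
\end{proof}

\subsection{The Energy: Proof of Theorem 6}
\begin{proof} Let $\ell_0 \leq \ell \leq L^{1/10}$. We have
$$ F(X) = \iint g_\ell(x-y) \, d\nu \, d\nu + \int f_\ell \, d\nu.$$
By \eqref{far}, the function $f_\ell$ is a sum of $O(N/\ell^d)$ $\ell$-bumps on $M$, so the second term is $O(N/\ell)$ by \eqref{bump}. In the first term we insert the weights $W_p$, as in \eqref{local}. Then \eqref{crude}, \eqref{chart} and \eqref{avg} show that it equals
$$ \int \theta(p)^\beta \langle g_\ell \rangle_p \, dm(p) + O(N \ell^{-1/2}).$$
By Lemma \ref{stress}, the number $\Gamma_N = F(X) / (N \int \rho^\beta d\omega)$ therefore satisfies
$$ \Gamma_N = \gamma(X, \ell) + O(\ell^{-1/2}).$$

Let $\widetilde X$ be a magnified minimizer with $N' \geq N$ points. The set $Z$ in Lemma \ref{paste} may be a flat picture of $\widetilde X$, and the roles of $X$ and $\widetilde X$ may be exchanged. Hence $|\gamma(X, \ell) - \gamma(\widetilde X, \ell)| \lesssim \ell^{-1/2}$. With $\ell = L^{1/10}$ we get
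$$ |\Gamma_N - \Gamma_{N'}| \lesssim N^{-1/(20d)} \qquad \mbox{for all}~N' \geq N.$$
So $\Gamma_N$ converges at this rate to a limit $\gamma_d$. The same comparison, with $\widetilde X$ on a second surface and $\ell \rightarrow \infty$, shows that the limit does not depend on $\Sigma$. Undoing the magnification gives
$$ \mathcal{E}_N = L^{d-1} \left( LVN + F(X) \right) = VN^2 + \Gamma_N N^{2 - 1/d} \int \rho^\beta \, d\omega,$$
which proves the theorem.
\end{proof}

\end{document}
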